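# Exact Shortest Paths on Polyhedral Surfaces in Truly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Finding shortest paths on a triangulated surface is a basic task in terrain analysis, graphics and motion planning. Near-linear algorithms are known for convex polytopes and other restricted inputs. For general surfaces with $n$ faces, the best established bound has been $O(n^2)$ since 1990. This paper gives a deterministic algorithm that computes the exact distance from a source to every vertex in $O(n^{15/8}\log^2 n)$ time. It applies to every orientable surface of constant genus, including terrains and non-convex polyhedra, and assumes neither well-shaped triangles nor general position. The algorithm divides the surface into cells, stores wavefronts only on cell borders, and moves each part of a wavefront across a whole cell in polylogarithmic amortized time.

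## 1 Introduction

The discrete geodesic problem asks for shortest paths along a triangulated surface in $\mathbb R^3$. It models travel over terrain and is a standard subroutine in mesh processing. A shortest path may cross a face anywhere, so searching the graph of edges does not solve it.

Mitchell, Mount and Papadimitriou [16] solved the problem in $O(n^2\log n)$ time, and Chen and Han [6] improved this to $O(n^2)$. Both algorithms follow beams of straight rays one face at a time. Since $\Theta(n)$ beams can each cross $\Theta(n)$ faces, this approach cannot beat quadratic time.

Faster exact algorithms exist for convex polytopes [20] and for certain realistic polyhedra [19]. Kapoor [13] announced an $O(n\log^2n)$ bound for the general case, but to our knowledge no complete proof has appeared, and later work treats the problem as unresolved (see [20]). Whether general surfaces admit an exact subquadratic algorithm is a long-standing open question [15, 23].

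This paper answers the question affirmatively. In outline, our algorithm resembles the parallel DBSCAN algorithms of Wang, Gu and Shun [24]. They split the input into cells and test whether two cells interact by using a wavefront recorded along a cell border. Two such wavefronts meet only once, so binary search can combine them, and tests whose outcome is already implied are skipped.

Their wavefronts bound unions of disks. For geodesic wavefronts, two new obstacles appear. A wavefront can cross a cell along many different sequences of faces, and it can leave through many edges, on most of which it is useless. We make three contributions.

1. A source-independent construction of a small set of face sequences that covers every way a shortest path can cross a cell.
2. A procedure that carries a wavefront across a cell in $O(\log^2 n)$ amortized time per beam, without listing the useless exits.
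3. A deterministic $O(n^{15/8}\log^2n)$-time algorithm for the discrete geodesic problem. As far as we know, it is the first with a proven truly subquadratic bound on general surfaces.

## 2 Preliminaries

**Problem Definition.** The input is a connected orientable triangulated surface $\Sigma\subset\mathbb R^3$ of constant genus, possibly with boundary. It has $n$ faces and a source vertex $s$. (Any point can be made a vertex by splitting its face.) We write $d(y)$ for the distance from $s$ to $y$ along $\Sigma$, and $|pq|$ for Euclidean distance. The goal is to find $d(v)$ for every vertex $v$.

Between consecutive vertices, a shortest path either follows an edge, or crosses edges at interior points and unfolds to a straight segment [16].

**Computational Model.** As in [6, 16], we use a real RAM with square roots.

**Gates and Corridors.** A *gate* is an edge together with one incident face, the face *behind* it. The other incident face, if any, is *ahead*. There are at most $3n$ gates. We identify a gate with an interval $[0,L]$ that runs from left to right when facing ahead.

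If $g$ has a face ahead, the third vertex of that face is the *tip* of $g$. The other two edges of that face, with this face behind them, are the left and right *successors* of $g$. Left and right *predecessors* are defined symmetrically.

A *corridor* is a sequence of gates $g_1\cdots g_k$, each a successor of the previous one. We *unfold* it by laying out copies of the face behind $g_1$ and of the faces ahead of its gates in the plane, allowing overlap. A corridor is *simple* if no gate repeats and $g_j$ is a successor of $g_i$ only when $j=i+1$.

**Walks.** A *walk* along $g_1\cdots g_k$ is a sequence $z_0,\dots,z_k$, where $z_0$ is a vertex of the face behind $g_1$ and $z_i\in g_i$. Its cost is $d(z_0)+\sum_i|z_{i-1}z_i|$. A path from $z_0$ through an unfolded corridor yields a walk that is no longer, by taking its first point on each gate.

Let $\delta_g(y)$ be the least cost of a walk that ends at $y$ on gate $g$, and call such a walk *optimal*. The minimum exists, because the triangle inequality in $\mathbb R^3$ lets us cut out repeated gates. The function $\delta_g$ is 1-Lipschitz, is at least $d$, and equals $d$ at the endpoints of $g$.

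Prefixes of optimal walks are optimal. Optimal walks are also *straight*: if $0<i<k$ and $z_i$ is interior to $g_i$, then $z_{i-1},z_i,z_{i+1}$ unfold to collinear points in this order. Otherwise sliding $z_i$ would lower the cost.

**Beams.** A *proper beam* $A$ consists of a corridor $g_1\cdots g_k$ and its *apex* $u$, the vertex opposite $g_1$ in the face behind $g_1$. Its *window* is the open interval of points $y\in g_k$ for which the unfolded segment $uy$ crosses the interior of every gate. We require the window to be nonempty, and call $uy$ the *ray* to $y$.

An *edge beam* consists of a single gate and one of its endpoints as apex $u$. Its window is the interior of the gate.

For both kinds, define $f_A(y)=d(u)+|uy|$ on the closed window, measuring in the unfolding. This function is convex and at least $\delta_{g_k}$. We call $A$ *optimal at* $y$ if $f_A(y)=\delta_{g_k}(y)$, and *useful* if it is optimal at some point of its open window.

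**Lemma 1.** *(a) Every optimal walk to an interior point $y$ of a gate ends with the ray of a beam that is optimal at $y$ and has $y$ in its window. (b) The corridor of a useful beam is simple, and its prefixes define useful beams.*

*Proof.* (a) Let $z_i$ be the last vertex on the walk. We could restart the walk there, so its cost up to $z_i$ is $d(z_i)$. If $z_i$ is not an endpoint of $g_{i+1}$, straightness makes the rest a ray of a proper beam. Otherwise the walk reaches $z_{i+1}$ along the edge, and straightness forces it to stop there. This gives an edge beam.

(b) Prefixes of an optimal ray are optimal. Suppose that $j>i+1$ and that $g_j$ either equals $g_{i+1}$ or is a successor of $g_i$. Then jumping from $z_i$ to $z_j$ gives another walk. It is strictly cheaper unless $z_{i+1}$ lies strictly between $z_i$ and $z_j$ in $\mathbb R^3$. That is impossible, because these three points lie on the boundary of one face, and the open segment $z_iz_j$ lies in its interior. ∎

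The next lemma is our analogue of the single-intersection property of wavefronts in [24]. It is proved in Appendix A.

**Lemma 2.** *Let $A\ne B$ be beams that end at the same gate and whose windows share an interval $O$. Then $f_A'-f_B'$ has a constant nonzero sign on $O$. Suppose $f_A(y)\ge f_B(y)$ for some $y\in O$. If the sign is positive, then $A$ is optimal at no point to the right of $y$. If it is negative, then $A$ is optimal at no point to the left of $y$.*

**Corollary 3.** *If $A$ is optimal at $y_1<y_2$, then no other beam is optimal at a point of its own window that lies in $(y_1,y_2)$.*

By Lemma 1, there are finitely many useful beams. By Lemma 2, each gate $g$ therefore splits into finitely many intervals with one optimal beam inside each. For $x\in[0,L)$, let $\lambda_g(x)$ be the beam that is optimal immediately to the right of $x$.

**Primitives.** We use two standard tools.

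*Separators* [8, 10]. For any $r$, the vertices of an $n$-vertex graph of bounded degree and constant genus can be partitioned in $O(n\log n)$ time into sets of size at most $r$, with $O(n/\sqrt r)$ edges between different sets.

*Funnels* [11, 14]. Consider a strip of $k$ unfolded triangles with an edge $e$ at one end and a vertex or edge at the other. The distance within the strip from $x\in e$ to that vertex or edge is a convex function of $x$ with $O(k)$ pieces. Each piece is a constant plus the distance to a point or a line, and the function can be computed in $O(k)$ time. (For an edge, attach a perpendicular half-strip to it and place the source at infinity.) Binary search then minimizes the sum of this function and any $f_A$ over an interval in $O(\log k)$ time.

## 3 Algorithm Overview

Algorithm 1 gives the overall structure. We divide the faces into *cells* of size at most $r$, and call the gates between different cells *portals*. For each portal $e$, we unfold the relevant ways of crossing the cell ahead of it into one tree-shaped polygon $T_e$.

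We then simulate the wavefront in order of distance, recording it only on portals. The wavefront on a portal is a list of disjoint *pieces*, each an interval with a beam. A piece is *pending* until the simulation reaches it, and then becomes *active*.

Active pieces compete for the boundary edges of $T_e$, and each keeps a contiguous range of them. A piece is forwarded immediately to the two ends of its range. The edges in between form *gaps*, which wait in a priority queue.

```
Algorithm 1: ShortestPaths(Σ, s)
1  divide Σ into cells
2  for each cell, run Routes
3  for each portal e, build T_e and its slots
4  put s in the queue with key 0
5  while the queue is not empty
6      remove an event with the smallest key
7      vertex u:          Settle(u)
8      pending piece R:   Activate(R)
9      gap of a piece R:  Forward(R, i) for its nearest side i,
                          and split the gap at i
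10 return the keys at which the vertices were settled
```

Section 4 describes Lines 1–3, and Section 5 describes the main loop. Section 6 contains the analysis.

## 4 Cell Preprocessing

### 4.1 Cell Computation

We apply the separator primitive to the dual graph of $\Sigma$, which has degree at most three. This gives cells of at most $r$ faces and $X=O(n/\sqrt r)$ portals. A gate is *internal* to a cell if the faces behind and ahead of it both belong to that cell.

### 4.2 Route Computation

Fix a cell. A *route* is a simple corridor whose first gate leads into a face of the cell and whose other gates are internal to the cell. It has at most $3r$ gates. A route is *live* if it is a contiguous part of the corridor of a useful beam. We compute a small set $\mathcal L$ that contains all live routes, without using $s$.

For a route $W$, let $\ell(W)$ be the distance within its unfolding from the vertex opposite its first gate, in the face behind that gate, to the tip of its last gate.

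Suppose that routes $W\ne W'$ have the same first gate and the same last gate. Write $W=PMQ$ and $W'=PM'Q$, where $P$ is the longest common prefix and $Q$ is the longest common suffix. Since both routes are simple, $P$ and $Q$ do not overlap, and $M$ and $M'$ are nonempty. Choose gates $a$ and $b$ as follows.

- If $M$ starts with the left successor of the last gate of $P$, let $a$ be the right predecessor of the first gate of $W$. Otherwise let $a$ be the left predecessor.
- If $M$ ends with the left predecessor of the first gate of $Q$, let $b$ be the right successor of the last gate of $W$. Otherwise let $b$ be the left successor.

**Lemma 4.** *If $\ell(W')\le\ell(W)$, then $aWb$ is not live.*

The proof is in Appendix B. Call $W$ *full* if $\mathcal L$ contains all four extensions of $W$ by one predecessor and one successor. Algorithm 2 allows only one full route for each pair of end gates.

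```
Algorithm 2: Routes
1  L := all routes with one gate
2  for k = 2, ..., 3r
3      add each route of length k whose prefix and suffix
       of length k-1 are both in L
4      while two full routes share their first and last gates
5          name them W and W' so that ℓ(W') ≤ ℓ(W)
6          delete aWb and every route that contains it
```

The set $\mathcal L$ stays closed under taking contiguous parts. By Lemma 4 and induction on length, it contains every live route at the end. Section 6.1 shows that $O(r^3)$ of its routes start at any one gate.

### 4.3 Portal Polygons

Let $e$ be a portal. For every route in $\mathcal L$ that starts with $e$, take a copy of the face ahead of its last gate. Glue it to the copy for the route that is one gate shorter. The result is a triangulated disk $T_e$ with no interior vertices.

The boundary of $T_e$ consists of $e$ and $m=O(r^3)$ *sides*, numbered from left to right. Side $i$ joins the *corners* $c_{i-1}$ and $c_i$. Every side is a copy of a gate, and every corner is a copy of a vertex.

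Let $\rho$ denote distance within $T_e$. Take $x\le x'$ on $e$ and $y\le y'$ on the sides. Paths from $x$ to $y'$ and from $x'$ to $y$ must meet, so
$$\rho(x,y)+\rho(x',y')\le\rho(x,y')+\rho(x',y).\tag{1}$$
If $y$ lies on a copy of gate $h$, then also
$$\delta_h(y)\le\delta_e(x)+\rho(x,y).\tag{2}$$

For every corner and every side, we store its distance from $x\in e$ as a funnel function. We also store the rigid motion that places each side in the unfolding.

**Slots.** Build a balanced binary tree over the sides. For a node $\nu$, let $\varphi_\nu(x)$ be the distance from $x$ to the nearest side below $\nu$. By (1), the function of the left child minus the function of the right child is non-decreasing in $x$. So there is a point $x_\nu$ such that the left child is at least as near before $x_\nu$, and the right child is at least as near after it.

We compute all $\varphi_\nu$ and $x_\nu$ by merging bottom-up. The points $x_\nu$ cut $e$ into at most $m$ half-open *slots*. Within a slot, each node has one fixed nearest side, which we find by descending the tree.

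Now take a beam $A$, an interval $J$ inside one slot, and a run of consecutive sides. The run is covered by $O(\log m)$ nodes. Hence in $O(\log^2n)$ time we can minimize $f_A(x)+\rho(x,y)$ over $x$ in the closure $\bar J$ and $y$ on the run, and report a side that attains the minimum.

## 5 Wavefront Propagation

A beam is stored as its unfolded apex $u$, the value $d(u)$, its window, and the number of portals in its corridor. A piece $R$ has a beam, whose function we write $f_R$, and a half-open interval $J_R=[a,b)$. The pieces of a portal are kept in a balanced search tree.

The key of a pending piece is the minimum of $f_R$ over $\bar J_R$. To *relax* an unsettled vertex with a value is to lower its key to that value, if the value is smaller.

### 5.1 Insert

$\mathrm{Insert}(A)$ adds a beam to the portal where it ends. We ignore $A$ if it was inserted before or if its corridor has more than $X$ portals. Otherwise we start a new piece with the window of $A$, including its left endpoint.

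While the new piece overlaps stored pieces, we compare it with the median of those pieces. Let $O$ be the overlap. By Lemma 2, we can name the two pieces $R$ and $R'$ so that $f_R-f_{R'}$ increases on $O$. Let $t\in\bar O$ be the point such that this difference is negative on $O$ before $t$ and positive on $O$ after $t$. We trim as follows.

- If $t<\sup O$, remove $[t,\infty)$ from $J_R$.
- If $t>\inf O$, remove $(-\infty,t)$ from $J_{R'}$.

The two intervals are now disjoint. Empty pieces are deleted along with their events, and trimmed pending pieces get new keys. Whatever remains of the new piece is stored as pending.

### 5.2 Activate

An active piece lies within one slot and has a *range* $[lo,hi]$ of sides, which may be empty. A second search tree holds the active pieces with nonempty ranges. We maintain the invariant
$$hi(R)\le lo(R')\quad\text{whenever $R$ lies to the left of $R'$ in this tree.}\tag{3}$$

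For $y$ on a side, define
$$G_R(y)=\min_{x\in\bar J_R}\bigl(f_R(x)+\rho(x,y)\bigr).$$
If $R$ lies to the left of $R'$, then (1) shows that $G_R-G_{R'}$ is non-decreasing along the sides.

The operation $\mathrm{Split}(R,R')$ uses binary search to find the least $t\ge1$ with $G_R(c_t)\ge G_{R'}(c_t)$, taking $t=m$ if there is none. It removes the sides after $t$ from the range of $R$, and the sides before $t$ from the range of $R'$.

```
Algorithm 3: Activate(R)
1  let y be the point that attains the key of R
2  restrict R to a slot that meets J_R and has y in its closure;
   the at most two leftover intervals become pending pieces
3  give R the range [1, m]
4  Split R against its nearest left neighbor with a nonempty range;
   repeat while this empties the neighbor's range but not R's
5  if R's range is nonempty, do the same on the right
6  for R and the at most two surviving neighbors that were split,
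   Forward both ends of the range (if nonempty) and update the gaps
```

Ranges only shrink, so Lines 4–5 restore (3).

A *gap* of $R$ is a maximal run of sides in its range that $R$ has not forwarded. By Line 6, every such side is strictly inside the range. Each gap is an event whose key is the minimum of $G_R$ over the gap, computed as in Section 4.3.

We compute this key when the gap is created or shortened. We do not recompute it when $J_R$ is trimmed.

### 5.3 Forward

$\mathrm{Forward}(R,i)$ relaxes the vertices at $c_{i-1}$ and $c_i$ with the values $G_R(c_{i-1})$ and $G_R(c_i)$.

If side $i$ is a portal and $R$ has a proper beam $A$, we also extend $A$ through $T_e$ to that side. Let $x_1$ and $x_2$ minimize $f_A+\rho(\cdot,c_{i-1})$ and $f_A+\rho(\cdot,c_i)$ over the whole closed window of $A$. The shortest paths from the apex to the two corners start through $x_1$ and $x_2$, and they bound the funnel of side $i$. So the rays that reach the interior of side $i$ are exactly those through $(x_1,x_2)$.

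If $x_1<x_2$, we insert the extended beam. It is identified by the pair $(A,i)$, so a dictionary detects repeated insertions.

### 5.4 Settle

$\mathrm{Settle}(u)$ fixes $d(u)$ to be the key of $u$. It relaxes the neighbors of $u$ along edges, and inserts the edge beams with apex $u$ on all portals incident to $u$.

It then considers each proper beam with apex $u$ and a single gate $g$. If $g$ is a portal, the beam is inserted. If $g$ is internal, we extend the beam along every route in $\mathcal L$ that starts with $g$, in constant time per route. During this traversal we relax every tip that a ray hits, and insert every extension that reaches a portal.

## 6 Analysis

### 6.1 Preprocessing

**Lemma 5.** *After each iteration of Algorithm 2, the routes of $\mathcal L$ that start at a given gate form a tree with $O(r^2)$ leaves and $O(r^3)$ nodes. The algorithm takes $O(r^4)$ time.*

*Proof.* Call a route *forking* if both of its extensions by a successor are in $\mathcal L$. Suffixes of a forking route are forking. So the forking routes that end at a gate $g'$ form a tree under extension by a predecessor.

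A node of this tree has two children only if it is full, and there is at most one full route for each first gate. The tree therefore has at most $3r+1$ leaves. Since routes are simple, a root-to-leaf path has at most one route that starts at a given gate $g$. Thus $O(r)$ forking routes run from $g$ to $g'$, and $O(r^2)$ start at $g$.

These are the branching nodes of the tree of routes that start at $g$. That tree has depth at most $3r$, which proves the first claim.

It follows that $\mathcal L$ has $O(r^3)$ routes of any one length, so each iteration adds $O(r^3)$ routes. We link every route to its prefix, its suffix and its extensions. Adding or deleting a route then takes constant time, as only the two end gates need a new simplicity check.

A route that becomes full in iteration $k$ has length $k-2$ and was already forking. There are $O(r^2)$ forking routes of that length, $O(r)$ for each last gate. For each one we spend $O(r)$ time to compute $\ell$ and compare it with the current full route for the same end gates. Summing over the $3r$ iterations gives $O(r^4)$. ∎

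All cells together take $O(nr^3)$ time. Each portal has $O(r^3)$ funnel functions of size $O(r)$, and merging them takes $O(r^4\log r)$ time. Lines 1–3 of Algorithm 1 therefore take $O(n\log n+nr^3+Xr^4\log r)$ time.

### 6.2 Correctness

We argue by induction over the events. Assume that every vertex settled so far received its true distance. Then every stored beam has the correct function, and every relaxation uses the length of an actual path from $s$.

A piece on $e$ *holds* $x\in[0,L)$ if it contains $x$ and its beam is $\lambda_e(x)$. It holds $L$ if it holds all points sufficiently close to $L$. In both cases $f_R(x)=\delta_e(x)$.

**Lemma 6.** *Once $\lambda_e(x)$ is inserted, some piece holds $x$ forever after. An active piece that holds a point has held it since its activation and never loses it.*

*Proof.* The initial interval of $\lambda_e(x)$ contains $x$. By Lemma 2, trimming removes $[t,\infty)$ or $(-\infty,t)$ only from a beam that is optimal nowhere in the interior of that set. A beam that is optimal immediately to the right of $x$ therefore never loses $x$. Finally, active pieces change their intervals only by trimming. ∎

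For $y$ on a side of $T_e$, let $x^*(y)$ be the largest minimizer of $\delta_e(x)+\rho(x,y)$ over $x\in e$.

**Lemma 7.** *If $y$ lies on side $i$ and an active piece holds $x^*(y)$, then $i$ is in the range of that piece.*

*Proof.* The range starts as $[1,m]$, so consider an operation $\mathrm{Split}(R,R')$. For the piece that holds $x^*(y)$, the value of $G$ at $y$ equals $\min_x(\delta_e(x)+\rho(x,y))$. For every piece, the value is at least this minimum.

If $R'$ loses side $i$, then $G_R(y)<G_{R'}(y)$, so $R'$ does not hold $x^*(y)$.

If $R$ loses side $i$, then $G_{R'}(y)\le G_R(y)$. If $R$ held $x^*(y)$, then $\bar J_{R'}$ would contain another minimizer. It would be larger than $x^*(y)$, because $J_R$ excludes its right endpoint. This contradicts the choice of $x^*(y)$. ∎

**Lemma 8.** *Let $\tau$ be the smallest key in the queue, or $\infty$ if the queue is empty. (a) Every vertex $v$ with $d(v)<\tau$ is settled. (b) Every point $x$ of a portal $h$ with $\delta_h(x)<\tau$ is held by an active piece.*

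*Proof.* Let $\tau'$ be the minimum of $\tau$ and the distances of all unsettled vertices. We prove (b) with $\tau'$ in place of $\tau$, and then show that $\tau'=\tau$.

*Portal points.* Call $x$ *regular* if one beam $B$ is optimal on a neighborhood of $x$. All but finitely many points are regular. Since $\delta_h$ is continuous and pieces are half-open, it suffices to treat regular points. We use induction on the number of gates of $B$, and first show that $B$ has been inserted.

The apex of $B$ has distance less than $\tau'$, so it is settled. If $B$ has no portal before its last gate, then Settle inserted it, because $\mathcal L$ contains all live routes.

Otherwise, let $e$ be the previous portal of $B$, and let the ray to $x$ cross $e$ at $x'$. Nearby rays are also optimal, so $x'$ is regular and its beam is the prefix of $B$ that ends at $e$. By induction, an active piece $R$ holds $x'$.

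The part of the corridor from $e$ up to, but excluding, $h$ is a live route. So $x$ has a corresponding copy $y$ on a side $i$ of $T_e$, and $\delta_e(x')+\rho(x',y)=\delta_h(x)$. By (2), $x'$ is a minimizer for $y$.

Any minimizer yields an optimal walk to $x$ that ends with the same gates. By Lemmas 1(a) and 2, this walk ends with the ray of $B$, so that minimizer is $x'$. Hence $x^*(y)=x'$, and Lemma 7 puts $i$ in the range of $R$.

If $i$ were in a gap, the key of that gap would be at most $\delta_h(x)<\tau$. So $R$ has forwarded $i$. The corridor of $B$ is simple and thus has at most $X$ portals, so $B$ was inserted.

By Lemma 6, some piece holds $x$. It is active, since otherwise its key would be less than $\tau$.

*Vertices.* Suppose that $v$ is unsettled and $d(v)=\tau'<\tau$. Then $v\neq s$. Let $u$ be the vertex before $v$ on a shortest path, and note that $u$ is settled. The path from $u$ to $v$ is an edge, or it is an optimal ray of a useful beam continued to the tip $v$.

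If it crosses no portal, then $\mathrm{Settle}(u)$ relaxed $v$ with $d(v)$.

Otherwise, let $e$ be the last portal it crosses. Then $v$ has a copy $c$ in $T_e$, other than $c_0$ and $c_m$, with $\min_x(\delta_e(x)+\rho(x,c))=d(v)$. As $\rho(x^*(c),c)>0$, we have $\delta_e(x^*(c))<\tau'$, so an active piece holds $x^*(c)$. By Lemma 7, its range contains a side incident to $c$. Either that side lies in a gap with key at most $d(v)$, or forwarding it relaxed $v$ with $d(v)$.

In every case the queue contains a key of at most $d(v)<\tau$, a contradiction. ∎

If the next event settles $v$ with key $\tau$, then $\tau\ge d(v)$, and Lemma 8(a) rules out $\tau>d(v)$. This completes the induction. When the queue is empty, all vertices are settled.

### 6.3 Number of Beams

**Lemma 9.** *There are $O(nX)$ beams that end at a portal, contain at most $X$ portals, and are optimal at some point of their closed window.*

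*Proof.* There are $2X$ edge beams on portals, so consider proper beams.

Let $x$ be an interior point of a gate $g$, and let $y$ be the tip of $g$ or an interior point of a successor. Say that $x$ *feeds* $y$ if some optimal walk ends with $x,y$. We need two facts.

- **(F1)** If $x$ feeds $y$, only one beam is optimal at $x$ and has $x$ in its window. Indeed, straightness fixes the direction of its ray, and hence $f'(x)$. Lemma 2 then fixes the beam.
- **(F2)** Order the points $y$ from the left endpoint of $g$, over the tip, to the right endpoint. If $x$ feeds $y$, $x'$ feeds $y'$, and $y$ precedes $y'$, then $x\le x'$. Otherwise the two segments cross, so $|xy'|+|x'y|<|xy|+|x'y'|$, and one of the two walks is not optimal.

*Useful beams.* These form a forest in which the parent of a beam is obtained by dropping its last gate. The forest has at most $3n$ roots.

Suppose that two beams $A$ and $B$ end at the same gate and each has two children. Then $A$ is optimal at points $x_1<x_2$ of its window that feed the left and right successors. Likewise $B$ is optimal at such points $x_3<x_4$. By (F1), the four points are distinct, and we may assume $x_1<x_3$. Then (F2) gives $x_3<x_2$, contradicting Corollary 3.

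So the forest has at most one branching node per gate, and at most $6n$ leaves. Each root-to-leaf path has at most $X$ beams that end at portals, which gives $O(nX)$ useful beams on portals.

*Tight beams.* Call a beam *tight* if it is optimal at a point $x$ of its window that feeds the tip. Suppose a tight beam has a right child, fed from $x_2$. By (F2), $x_2$ is at least as large as every point that feeds the tip. By (F1) and Corollary 3, no other beam is tight at a point of $[x,x_2]$. So this beam is the rightmost tight beam at its gate.

The same argument applies to left children. Thus all but two tight beams per gate are leaves, and there are $O(n)$ tight beams.

*Other beams.* Such a beam is optimal at an endpoint of its window. The ray to this endpoint passes through an endpoint of one of its gates. Let $g_i$ be the first gate where this happens.

If $i=1$, the ray starts along an edge of the first face. If $i>1$, the ray hits the tip of $g_{i-1}$, and the prefix ending at $g_{i-1}$ is a tight beam. In all, there are $O(n)$ possibilities for the apex and the initial direction of the ray.

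Fix one possibility, and fix the side of the ray on which the beam lies. All such beams contain the rays sufficiently close on that side, so their corridors are prefixes of one another. At most $X$ of them end at a portal and contain at most $X$ portals. ∎

### 6.4 Running Time

**Activations.** Suppose a piece $R$ on $e$ is activated with key $\tau=f_R(y)$. Then its beam is optimal at $y$. Otherwise $\delta_e<\tau$ at points of $J_R$ near $y$. Lemma 8(b) would place these points in an active piece, although they lie in the pending piece $R$.

A beam is inserted once, and its interval is divided only at slot boundaries. So it is activated at most once per slot. If it is activated in $j\ge2$ slots, then at least $j-2$ of them lie between two points where it is optimal. By Lemma 1(a) and Corollary 3, each slot has this property for at most one beam. Lemma 9 now bounds the number of activations by $O(nX+Xr^3)$.

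**Gap Events.** Suppose a gap of $R$ is removed with key $\tau$, and side $i$ is forwarded. The key was computed as $f_R(x)+\rho(x,y)$ for some $x\in e$ and some $y$ on side $i$. Hence $\delta_e(x^*(y))+\rho(x^*(y),y)\le\tau$.

Since $1<i<m$, side $i$ does not touch $e$, and so $\delta_e(x^*(y))<\tau$. By Lemma 8(b), an active piece holds $x^*(y)$. By Lemmas 6 and 7, that piece keeps $i$ in its range forever. Because $i$ is strictly inside the range of $R$, invariant (3) shows that this piece is $R$.

Again by (3), no other piece can later have $i$ strictly inside its range, and $i$ no longer lies in a gap of $R$. So each side is forwarded by at most one gap event, and there are $O(Xr^3)$ gap events.

**Cost of Activate and Forward.** Each Split and each gap key takes $O(\log^2n)$ time. An activation performs at most two Splits, plus one for each neighbor whose range it empties. Each range is emptied at most once.

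An activation also forwards at most six sides, and creates or shortens $O(1)$ gaps. Deleted gaps are charged to their creation. A gap event forwards one side and creates at most two gaps. Forward takes $O(\log n)$ time and makes at most one call to Insert.

**Cost of Insert.** If a comparison trims the new piece, the number of pieces that it overlaps at least halves. Otherwise the median piece loses the entire overlap. It is then deleted, unless it is the first or last overlapped piece, in which case at most two pieces were overlapped.

An insertion therefore makes $O(\log n)$ comparisons, plus one per deleted piece. Each comparison takes $O(\log n)$ time, and each deletion is charged to the creation of the piece.

**Cost of Settle.** By Lemma 5, Settle visits $O(r^3)$ routes for each face incident to the vertex. Over all vertices it takes $O(nr^3)$ steps and makes $O(nr^3)$ insertions.

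Adding the preprocessing, the total time is
$$O\bigl((nX+nr^3+Xr^4)\log^2n\bigr)=O\bigl((n^2/\sqrt r+nr^{7/2})\log^2n\bigr).$$
Choosing $r=\lceil n^{1/4}\rceil$ gives our main result.

**Theorem 10.** *Let $\Sigma$ be a connected orientable triangulated surface in $\mathbb R^3$ of constant genus, possibly with boundary, that has $n$ faces. The exact distances along $\Sigma$ from a given source to all vertices can be computed deterministically in $O(n^{15/8}\log^2n)$ time.*

To recover a shortest path, store with each vertex the edge, ray, or beam and entry point that gave its final key. We follow this record backward until we meet a vertex, and repeat. Each step needs at most one funnel computation, so the path is recovered in $O(nr)$ time.

## 7 Related Work

Sharir and Schorr [21] gave an $O(n^3\log n)$ algorithm for convex polytopes, and O'Rourke, Suri and Booth [18] gave an $O(n^5)$ algorithm for general surfaces. Mitchell, Mount and Papadimitriou [16] introduced the continuous Dijkstra method for surfaces. Our windows and trimming descend from their work. The bound of one branching node per gate in Lemma 9 is a form of the "one angle, one split" rule of Chen and Han [6]. Practical versions of both algorithms appear in [22, 25].

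Hershberger and Suri [12] propagate wavefronts through a subdivision to obtain $O(n\log n)$ time among polygonal obstacles in the plane. Schreiber and Sharir [20] and Schreiber [19] extend this method to convex and realistic polyhedra. Their subdivisions rely on the geometry of these inputs, whereas our cells depend only on the dual graph.

For general surfaces, Varadarajan and Agarwal [23] obtain constant-factor approximations in subquadratic time. Aleksandrov, Maheshwari and Sack [2] obtain $(1+\varepsilon)$-approximations, with bounds that depend on the shapes of the triangles.

Mount [17] proved that shortest paths on a convex polytope have $O(n^4)$ edge sequences, and Agarwal et al. [1] showed how to compute them. Lemma 5 gives a bound of the same order within a cell. Its proof borrows the method of special factors from combinatorics on words [4], which has also been applied to polygonal billiards [5].

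Fakcharoenphol and Rao [7] speed up Dijkstra's algorithm on planar graphs by combining separators with inequalities such as (1). Our ranges and gaps adapt their Monge heap to intervals that are discovered and trimmed during the search. The wavefront test that Wang, Gu and Shun [24] parallelize is due to Gan and Tao [9], who credit the idea to Bose et al. [3].

## 8 Conclusion

Exact shortest paths on general polyhedral surfaces can be computed in truly subquadratic time. The saving comes from keeping wavefronts only on cell borders and letting their pieces compete for the exits of each cell. The algorithm is sequential, and we have not implemented it. Its exponent is limited by the size of the portal polygons, which cover all possible sources. It remains open whether near-linear time is achievable, and whether the method has a low-depth parallel version.

## A Proof for Beams in Section 2

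We prove Lemma 2. The derivative $f_A'(y)$ is the cosine of the angle between the ray to $y$ and the gate. If $f_A'(y)=f_B'(y)$ at some $y\in O$, the two rays arrive in the same direction. Traced backward, they cross the same gates and stop at the same first vertex, so $A=B$. Hence the continuous function $f_A'-f_B'$ has a constant nonzero sign on $O$.

By symmetry, assume the sign is positive. Let $f_A(y)\ge f_B(y)$, and let $y'>y$ lie in the closed window of $A$. Write $g$ for the common last gate. We show that $\delta_g(y')<f_A(y')$.

If $A$ is an edge beam, then $f_A'=1$. Choose $y''\in O$ between $y$ and $y'$. Then
$$\delta_g(y')\le f_B(y'')+|y''y'|<f_A(y'')+|y''y'|=f_A(y').$$
If $B$ is an edge beam, then $f_B'=-1$ on the whole gate, so $f_B(y')<f_A(y')$.

Now let both beams be proper. Unfold the corridor of $A$, with apex $p$. Apart from $p$ and the side $py'$, the triangle $pyy'$ is swept by rays to points of the open window, so it contains no vertex.

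Since $f_A'(y)>f_B'(y)$, the ray of $B$ traced backward from $y$ enters this triangle. It cannot end in the interior, so it reaches the side $py'$ at a point $z\notin\{p,y'\}$. Let $\alpha$ and $\beta$ be the costs of the rays of $A$ and $B$ up to $z$. Then
$$\beta+|zy|=f_B(y)\le f_A(y)<\alpha+|zy|,$$
where the last step holds because $p$, $z$ and $y$ are not collinear. Hence $\beta<\alpha$.

Every gate of $A$ crosses the triangle from $py$ to $py'$. The gates that meet $py'$ strictly beyond $z$ also cross $zy$, so they are the last gates of $B$ as well. Following $B$ to $z$ and then going straight to $y'$ therefore yields a walk along the corridor of $B$. Its cost is at most $\beta+|zy'|<f_A(y')$. ∎

## B Proof for Routes in Section 4.2

We prove Lemma 4. Suppose that an optimal ray $S$ of a useful beam passes through $aWb$. Let $D$ be the shortest path that defines $\ell(W')$. It runs from the vertex $u$ behind the first gate to the tip $v$ of the last gate.

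Consider the disk formed by unfolding $P$. It is part of the unfoldings of both $W$ and $W'$. By symmetry, suppose $M$ starts with the left successor, so that $a$ is the right predecessor. Going around the boundary of the disk, we meet $u$, then $a$, then the first gate of $M'$, and then the first gate of $M$.

The ray $S$ enters the disk through the interior of $a$ and leaves through the interior of the first gate of $M$. It therefore separates $u$ from the first gate of $M'$, and so $D$ meets $S$ at a point $p$ in this disk.

The same argument in the unfolding of $Q$ gives a second meeting point $q$. Since $M$ and $M'$ are nonempty, $p$ precedes $q$ on both paths.

Follow $D$ from $u$ to $p$, then $S$ to $q$, and then $D$ to $v$. This path lies in the unfolding of $W$, so its length is at least $\ell(W)\ge\ell(W')$. Hence the part of $S$ from $p$ to $q$ is at least as long as the corresponding part of $D$.

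Now replace that part of $S$ by the part of $D$. This yields a walk of no greater cost, which is therefore optimal, and whose corridor has $W'$ in place of $W$. It agrees with $S$ up to and including its point on $a$.

By straightness, applied at one gate after another, this walk must keep following $S$. It then leaves the last face of the unfolding of $P$ through the interior of the first gate of $M$. But its corridor requires it to leave through the first gate of $M'$, a contradiction. ∎
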